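\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\kk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Factors of dynatomic polynomials]{Bounded factorization of dynatomic polynomials over function fields}
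\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field over an algebraically closed field of characteristic $0$, and let $f\in K[z]$ have degree $d\geq 2$. The points of period $n$ of $f$ are roots of the dynatomic polynomial $\Phi_n$. We prove that the number of irreducible factors of $\Phi_n$ over $K$ is bounded independently of $n$ if and only if $f$ is not isotrivial. This is a dynamical counterpart of Igusa's theorem on torsion points of elliptic curves. It was previously known for particular families, such as $z^d+t$. More precisely, we determine the degree over $K$ of every periodic point up to a constant factor. The proof is unconditional and makes no assumption on the critical orbits.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $\kk$ be an algebraically closed field of characteristic $0$, and let $K$ be a finitely generated extension of $\kk$. Let $f\in K[z]$ with $d=\deg f\geq 2$, and write $f^n$ for its $n$th iterate. The \emph{dynatomic polynomials} $\Phi_n\in K[z]$ are defined by
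\[
f^n(z)-z=\prod_{m\mid n}\Phi_m(z).
\]
Every point of exact period $n$ is a root of $\Phi_n$. When $K$ is the function field of a curve, the irreducible factors of $\Phi_n$ correspond to the components of the $n$th dynatomic curve of the family $f$.

Periodic points play the role of torsion points on an elliptic curve. If an elliptic curve over $K$ has nonconstant $j$-invariant, then by Igusa's theorem~\cite{Igusa,CoxParry} the Galois group of its torsion points has finite index in $\mathrm{SL}_2(\widehat\Z)$. In particular, the points of exact order $n$ form a bounded number of Galois orbits. We prove the same bound for polynomial dynamical systems. Recall that $f$ is \emph{isotrivial} if it is conjugate, by a linear polynomial over $\overline K$, to an element of $\kk[z]$.

\begin{thm}\label{main}
Let $f\in K[z]$ have degree at least $2$. The following are equivalent:
\begin{enumerate}
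\item The polynomial $f$ is not isotrivial.
\item The number of irreducible factors of $\Phi_n$ over $K$, counted with multiplicity, is bounded independently of $n$.
\end{enumerate}
\end{thm}

One cannot ask for irreducibility in (2). If $f=g^2$ and $n$ is odd, the points of period $n$ of $g$ give a factor of $\Phi_n$ of degree about $d^{n/2}$. If $f$ is odd and $n$ is even, so do the solutions of $f^{n/2}(z)=-z$. Our second theorem shows that symmetries of these two kinds account for all points of small degree.

Let $f$ be non-isotrivial. Let $\Gamma$ be the group of linear polynomials over $\overline K$ that commute with an iterate of $f$. Let $g$ be a polynomial of least degree $\geq2$ that commutes with an iterate of $f$. For a periodic point $x$, let $\nu(x)$ be the least $m\geq1$ with $g^m(x)\in\Gamma x$.

\begin{thm}\label{degree}
Let $f\in K[z]$ be non-isotrivial. There is a constant $C\geq1$ such that every periodic point $x\in\overline K$ satisfies
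\[
C^{-1}(\deg g)^{\nu(x)}\leq [K(x):K]\leq C(\deg g)^{\nu(x)}.
\]
In particular, if $\Gamma$ is trivial and $g=f$, then every point of exact period $n$ has degree at least $C^{-1}d^n$ over $K$.
\end{thm}

The proof compares two estimates for the ramification of the curve defined by a single periodic point $x$. Let $D$ be its degree, and let $\chi$ be the sum of the canonical heights of the critical points. A discriminant estimate allows at most $\chi D\log_dD+O(D)$ ramification points. In the other direction, each of the $\nu$ positions in the cycle of $x$ forces $(\chi-O(1/\nu))D$ ramification points, near the parameters where that position meets a critical point. The leading constants agree, so $\log_dD\geq\nu-O(1)$.

The second estimate is the hard one. A component of small degree contains a vanishing proportion of all cycles, so statements about typical cycles say nothing about it. We use arithmetic equidistribution to show that every component behaves typically, down to exponentially small scales. Equidistribution of pairs shows that two positions in the cycle rarely claim the same ramification. For towers of preimages, Bridy and Tucker~\cite{BT} likewise isolate the ramification due to one critical encounter, and discard double encounters with the help of the Medvedev--Scanlon theorem.

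Section~\ref{background} reviews earlier work and states the results that we quote. Section~\ref{reductions} reduces the problem to a curve over a number field. Sections~\ref{green}, \ref{upper} and~\ref{equi} treat Green functions, the discriminant and equidistribution. The lower bound for ramification occupies Sections~\ref{intersections} and~\ref{monodromy}, and Section~\ref{proofs} assembles the proofs. We do not determine the exact number of factors, and we do not treat rational functions.

\section{Background}\label{background}

For an introduction to dynatomic curves, see~\cite[Chapter 4]{Silverman} and~\cite[Section 9]{Trends}. The basic problem is the following.

\begin{question}
For a given family $f$, how many irreducible factors does $\Phi_n$ have, and how large are they?
\end{question}

Bousch~\cite{Bousch} proved that $\Phi_n$ is irreducible for $z^2+t$. The family $z^d+t$ was treated by Lau and Schleicher~\cite{LS} and by Morton~\cite{Morton}, whose results cover some further explicit families; see also~\cite{GaoOu}. Manes~\cite{Manes} showed that automorphisms of a rational function can force reducibility. Doyle and Poonen~\cite{DP} proved that the gonality of the dynatomic curves of $z^d+t$ tends to infinity. For general one-parameter families, Ji and Xie~\cite{JiXie} recently proved growth of the gonality, and of the genus relative to the degree. Over number fields, Yap~\cite{Yap} and Yap and Dinh~\cite{YD} gave exponential lower bounds for the degree of the field generated by all points of period $n$. These general results do not bound the number of components independently of $n$.

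We use two substantial results. The first is due to Ritt and to Medvedev and Scanlon~\cite{MS}. We quote it from~\cite[Theorem 2.2 and Proposition 2.3]{Nguyen}. It applies to every non-isotrivial $f$.

\begin{thm}\label{MS}
Let $f$ be a polynomial of degree at least $2$ over an algebraically closed field of characteristic $0$. Suppose that it is not conjugate to a power map or to plus or minus a Chebyshev polynomial. Define $\Gamma$ and $g$ as above.
\begin{enumerate}
\item The group $\Gamma$ is finite cyclic, and there is an $s$ prime to $|\Gamma|$ with $g\circ L=L^s\circ g$ for all $L\in\Gamma$. The polynomials $f$ and $g$ have a common iterate. The nonconstant polynomials commuting with an iterate of $f$ are the $L\circ g^i$ with $L\in\Gamma$ and $i\geq0$.
\item An irreducible plane curve that is periodic under $f\times f$ is a horizontal or vertical line, or is given by $z_2=h(z_1)$ or $z_1=h(z_2)$ with $h=L\circ g^i$.
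\end{enumerate}
\end{thm}

The second is proved by Favre and Gauthier~\cite[Section 1]{FG}, who note that it also follows from work of Trucco.

\begin{thm}\label{FG}
Let $f\in\C((u))[z]$ have degree at least $2$, and let $a\in\C((u))$. Then one of the following holds: the orbit of $a$ tends to infinity; $a$ lies in a preperiodic closed ball whose radius is an integral power of $|u|$; or the orbit of $a$ has compact closure in $\C((u))$.
\end{thm}

We also use two classical facts. By P\'olya's inequality, if $P\in\C[t]$ is monic of degree $n\geq 1$, then $\{|P|\leq r^n\}$ has area at most $\pi r^2$. By Fatou's theorem, only finitely many periodic points of $f$ are \emph{parabolic}, that is, have a root of unity as multiplier. Each of these is a root of at most two $\Phi_n$, and so has bounded multiplicity in $f^n(z)-z$. Every other periodic point is a simple root of exactly one $\Phi_n$ (see~\cite[Theorem 4.5]{Silverman}).

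\section{Reductions and Obstructions}\label{reductions}

\begin{prop}\label{obstruction}
If $f$ is isotrivial, then the number of irreducible factors of $\Phi_n$ is unbounded.
\end{prop}
\begin{proof}
All periodic points lie in one finite extension of $K$, so the factors have bounded degree.
\end{proof}

The upper bound in Theorem~\ref{degree} is clear, since $x$ is a root of $g^{\nu(x)}(z)-L(z)$ for some $L\in\Gamma$. Call a polynomial of degree $d$ \emph{centered} if its coefficient of $z^{d-1}$ vanishes.

\begin{prop}\label{reduce}
It suffices to prove the lower bound in Theorem~\ref{degree} when $f=g$ is monic and centered and $K$ has transcendence degree $1$ over $\kk=\Qbar$.
\end{prop}
\begin{proof}
A finite extension of $K$ changes degrees by bounded factors, so we may assume that $g\in K[z]$ is monic and centered. The polynomials $f$ and $g$ have the same periodic points and the same $\Gamma$. If $g$ were in $\kk[z]$, then $f$ would permute infinitely many constants and so lie in $\kk[z]$. Hence we may replace $f$ by $g$, and some coefficient is transcendental over $\kk$. Complete it to a transcendence basis and adjoin the other basis elements to the constants. We may then assume that $K$ has transcendence degree $1$ over $\kk$.

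For any monic, centered, non-isotrivial $f$ of degree $d$, the elements of $\Gamma$ are rotations $z\mapsto\zeta z$. By Theorem~\ref{MS}(1) they satisfy $f(\zeta z)=\zeta^df(z)$, so $|\Gamma|\leq d$. The same theorem then shows that a polynomial commuting with some iterate of $f$ commutes with $f^{(d!)^2}$. So having $\deg g=d$ and a given $\Gamma$ is a constructible condition on $f$, defined over $\Qbar$.

Spread out $K$ to a family of smooth connected curves over a finitely generated $\Qbar$-subalgebra of $\kk$. A general closed fiber gives a function field $K_0/\Qbar$ and a non-isotrivial $\bar f\in K_0[z]$ satisfying the same constructible condition. Extend this specialization to a place of $\kk$, then to $K$ with residue field $K_0$, and then to $\overline K$. Periodic points are integral at this place, and $[K_0(\bar x):K_0]\leq[K(x):K]$. Two distinct periodic points have the same reduction only if that reduction is parabolic, and only finitely many points have parabolic reduction. Thus $\nu(\bar x)=\nu(x)$ with finitely many exceptions.
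\end{proof}

We keep these assumptions until Section~\ref{proofs}. We write $\xi_i=f^i(\xi)$ for any point or function $\xi$. After a finite extension, $K=\Qbar F$, where $F$ is a finite extension of $\Q(t)$ containing $\Gamma$, the coefficients of $f$ and its critical points. We choose $t$ so that the coefficients lie in the integral closure $\cO$ of $\Q[t]$ in $F$.

Let $B$ be the smooth affine curve of complex points of $\cO$, which may be disconnected, and let $\overline B$ be its completion. For a function on $B$ or on a cover of $B$, a prime denotes $d/dt$. We write $d\lambda$ for area measure in the coordinate $t$, and measure discs $D(b,r)\subset B$ in this coordinate. For $a\in\cO$ and a pole $v\in\overline B$ of $t$, put
\[
G_v(a)=\lim_{i\to\infty}d^{-i}\max(0,-\ord_va_i),\qquad
\hh(a)=\sum_vG_v(a),\qquad \chi=\sum_{c}\hh(c).
\]
Here $c$ runs over the critical points with multiplicity. Enlarging $F$ only rescales $\hh$. The next lemma absorbs all relations between critical points.

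\begin{lem}\label{types}
After enlarging $F$, there are an integer $p\geq1$ and a finite set $\cA\subset\cO$ of points of positive height with the following properties. Write $e_a$ for the local degree of $f^p$ at $a\in\cA$.
\begin{enumerate}
\item For $a\in\cA$, no $a_i$ with $i\geq p$ is critical, and no $a_i$ with $i\geq1$ lies in $\cA$.
\item We have $\sum_{a\in\cA}(e_a-1)\hh(a)=\chi$.
\end{enumerate}
\end{lem}
\begin{proof}
Call a critical point $c$ of positive height terminal if no $c_i$ with $i\geq1$ is critical. Every critical point of positive height reaches a unique terminal one, in fewer than $p$ steps for some fixed $p$. Let $\cA$ be the set of $a$ with $a_{p-1}$ terminal. Then (1) is clear. We have $e_a-1=\sum_{i<p}\ord_a(\partial_zf\circ f^i)$, and the $d^i$ preimages of $c$ under $f^i$ have total height $\hh(c)$. So the index $i$ contributes to the sum in (2) the heights of those $c$ for which $c_{p-1-i}$ is terminal.
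\end{proof}

Let $\cC$ be the union of $\Gamma\cA$ and the set of critical points. From now on, $C$ denotes a constant that does not depend on the periodic point under consideration.

Choose an integer $Q\geq1$ whose products with the coefficients of $f$ and the elements of $\cC$ are integral over $\Z[t]$. The ultrametric inequality shows that
\begin{equation}\label{integral}
Qx\ \text{ and }\ Q^{d^i}c_i\ \text{ are integral over }\Z[t]
\end{equation}
for all periodic $x$ and all $c\in\cC$. For $b\in B$, the filled Julia set $\cK_b$ of $f_b$ lies in $\{|z|\leq(2+|t(b)|)^C\}$. Thus if $x$ has bounded degree over $F$, the minimal polynomial of $Qx$ over $\Q(t)$ has bounded degrees and bounded integer coefficients. So there are only finitely many such $x$.

\section{Green Function Estimates}\label{green}

Let $G_b(z)=\lim d^{-i}\log^+|f_b^i(z)|$, and let $\mu_b$ be the equilibrium measure of $f_b$. Thus $G_b(z)=\int\log|z-z_1|\,d\mu_b(z_1)$. We normalize $dd^c$ so that $dd^c\log|z|$ is the unit mass at $0$. For a holomorphic function $\xi$ on an open subset of $B$, write $G(\xi)$ for $b\mapsto G_b(\xi(b))$, and put $T_\xi=dd^cG(\xi)$. This is a positive measure, and $T_{\xi_i}=d^iT_\xi$.

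Let $S\subset\overline B$ consist of the poles of $t$ and the zeros of $dt$. Fix a smooth metric on $\overline B$, and let $B_H$ be the set of points at distance at least $e^{-H}$ from $S$.

\begin{lem}\label{basic}
Let $H\geq1$ and let $l\geq1$ be an integer.
\begin{enumerate}
\item We have $\bigl|G_b(z)-\log^+|z|\bigr|\leq CH$ on $B_H\times\C$.
\item Along a path in $B_H\times\C$ of length $r$ in the coordinates $(t,z)$, the function $G$ changes by at most $CHd^{-l}+e^{CHl}r$.
\item If $\theta\geq0$ is smooth with support in $B_H$, then
\[
\int\theta\,dT_\xi\leq e^{CHl}\int\theta\,(1+|\xi'|^2)\,d\lambda+CHd^{-l}\int|dd^c\theta|.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Put $G^{(l)}=\frac12d^{-l}\log(1+|f^l|^2)$. The function $G^{(1)}-G^{(0)}$ is smooth on $B\times\mathbb P^1$. Over $B_H$ it is bounded by $CH$, and both it and $f$ have derivatives at most $e^{CH}$ for the spherical metric. Telescoping gives $|G-G^{(l)}|\leq CHd^{-l}$, also for $l=0$. The chain rule bounds the gradient of $G^{(l)}$ and the spherical derivative of $f^l$ by $e^{CHl}$. This gives (1) and (2), and (3) follows on integrating by parts.
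\end{proof}

Applying (1) to the iterates of $a\in\cO$ shows that $T_a$ has total mass $\hh(a)$. It follows that
\begin{equation}\label{positive}
\chi>0.
\end{equation}
Otherwise $G(c)$ would be harmonic and nonnegative on $B$, hence locally constant, for every critical point $c$. But $\max_cG(c)$ is a proper function on the space of monic centered polynomials~\cite{BH}. So the coefficients of $f$ would be bounded, hence constant.

The measure $T_a$ need not have compact support. The next lemma adds a rate to the continuity theorem of Favre and Gauthier~\cite{FG}, by refining their argument and that of Ghioca and Ye~\cite{GY}.

\begin{lem}\label{decay}
There is $\kappa\in(0,1)$ such that $T_a(B\setminus B_H)\leq CH^{-1-\kappa}$ for all $a\in\cC$ and $H\geq1$.
\end{lem}
\begin{proof}
Let $u$ be a local coordinate at a point of $S$, and apply Theorem~\ref{FG}. If the orbit of $a$ tends to infinity, then $G(a)$ is positive, hence harmonic, for small $u\neq0$. In the other cases we show that $G(a)$ is within $CH^{-\kappa}$ of a constant on $0<|u|\leq e^{-H}$. Jensen's formula between the radii $e^{-2H}$ and $e^{-H}$ then gives the lemma.

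Suppose that $a$ lies in a preperiodic ball. Pass to iterates of $a$ and $f$, and conjugate by an affine map whose coefficients are Laurent polynomials in $u$. We may then assume that $a$ and the coefficients of $f$ are holomorphic at $u=0$. If the leading coefficient does not vanish there, then $G(a)$ is H\"older continuous at $0$, as in the proof of Lemma~\ref{basic}(2). Otherwise $|f(z)|\leq C\max(1,|z|)^{d-1}$ whenever $|uz|\leq1$. So on $|u|=e^{-H}$ we have $\log^+|a_i|\leq C(d-\frac12)^i$ as long as the right side is at most $H$. The largest such $i$ gives $G(a)\leq CHd^{-i}\leq CH^{-\kappa}$.

Finally, suppose that the orbit has compact closure. Let $\phi(H)$ be the maximum of $G(a)$ on $|u|=e^{-H}$. Fix a large integer $N$. Each $a_i$ is congruent modulo $u^N$ to a Laurent polynomial $P_i$ from a finite set. For $H$ large in terms of $N$, and with constants independent of $N$, we have
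\[
\log^+|P_i|\leq CH,\qquad \log|a_i-P_i|\leq d^i\phi(H)+CH\qquad\text{on }|u|=e^{-H}.
\]
By the Schwarz lemma, the second bound improves by $NH$ on $|u|=e^{-2H}$. Thus $\phi(2H)\leq CHd^{-i}$ whenever $d^i\phi(H)\leq NH$, a condition that holds for $i=0$. Taking $i$ as large as possible gives $\phi(2H)\leq Cd\,\phi(H)/N\leq\phi(H)/2$. By the maximum principle on annuli, $\phi(H)=O(1/H)$.
\end{proof}

We now describe the cutoff functions that we use. A \emph{gauge} is a real linear combination $u$ of functions $\log(|h_1|^2+\dots+|h_s|^2)$, with each $h_i$ meromorphic on $\overline B$. Its \emph{mass} is the total variation of $dd^cu$. For example, $\log|h|$ has mass $2\deg h$. Fix a smooth function $\theta_0$ with values in $[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\frac1{10},\infty)$. Let $\theta_H$ be a standard bump function equal to $1$ on $B_H$ and supported in $B_{H+1}$. The \emph{cutoff} of $\{b\in B_H:u_1\leq0,\ u_2\leq0\}$ is $\theta=\theta_H\theta_0(u_1)\theta_0(u_2)$, and similarly with fewer gauges. The flux of $u$ through any level curve is at most its mass, and hence so is $\int_{0\leq u\leq1}du\wedge d^cu$. Therefore
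\begin{equation}\label{cutoff}
\int|dd^c\theta|\leq C(1+\operatorname{mass}u_1+\operatorname{mass}u_2).
\end{equation}

\begin{lem}\label{loj}
Let $a,c\in\cC$ and $i\geq0$, with $a_i\neq c$. Then for all $X>0$,
\[
T_c\{|a_i-c|\leq e^{-d^iX}\}\leq C\min(1,X^{-1-\kappa/2}).
\]
\end{lem}
\begin{proof}
We may assume that $X$ is large. Put $H=X^{1-\kappa/4}$. Lemma~\ref{decay} handles the complement of $B_H$. Inside $B_H$, take the cutoff given by the gauge $d^{-i}\log|a_i-c|+X$, which has bounded mass. By \eqref{integral}, the norm of $Q^{d^i}(a_i-c)$ is a nonzero element of $\Z[t]$ of degree at most $Cd^i$. On the support of the cutoff it is at most $\exp(d^i(CH-X))$. By P\'olya's inequality the support has area at most $Ce^{-X/C}$. Now apply Lemma~\ref{basic}(3) with $l=\lceil\log^2X\rceil$.
\end{proof}

\section{The Discriminant}\label{upper}

Let $x$ be a periodic point. Put $M=[F(x):F]$ and $D=[K(x):K]$, and note that $F(x_j)=F(x)$ for all $j$. Let $Y\to B$ be the branched cover of degree $M$ given by $F(x)$. Each component of $Y$ has degree $D$ over a component of $B$, and the $x_j$ are holomorphic functions on $Y$. Let $\Ram(Y)$ be the degree of the ramification divisor of $Y\to B$.

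Bounds of order $D\log D$ for discriminants of points in a filled Julia set are due to Benedetto~\cite{Benedetto} and Baker~\cite{Baker}. We need the exact leading constant.

\begin{prop}\label{fekete}
We have $\Ram(Y)\leq M(\chi\log_dD+C)$.
\end{prop}
\begin{proof}
Let $v$ be a pole of $t$, with $|\cdot|=e^{-\ord_v}$, and put $L_v=\sum_cG_v(c)$. We claim that any $D$ periodic points $p_1,\dots,p_D$ satisfy
\begin{equation}\label{local}
\sum_{i\neq j}\log|p_i-p_j|\leq L_vD\log_dD+CD.
\end{equation}
For each component of $Y$, the discriminant of $x$ is a nonzero regular function with at least as many zeros as that component has ramification. So the proposition follows by summing \eqref{local} over the poles and the components.

Fix $R>1$ in the value group, larger than the absolute value of every periodic point. As the residue field is $\C$, we can choose $y$ with $|y|=R$ and $|y-c_i|=\max(R,|c_i|)$ for all $i$ and all critical $c$. Let $P=f^s-y$. By the chain rule,
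\[
\sum_{P(z)=0}\log|\partial_zP(z)|=\sum_{i=1}^sd^{s-i}\sum_c\log|c_i-y|=sd^sL_v+O(d^s).
\]
Let $z_0$ be a root of $P$, and let $r$ be the radius of the closed disc about $z_0$ on which $\sup|P|=R$. In the open disc $|P|<R$, so that disc contains no periodic point and no zero of $\partial_zP$. Since the residue characteristic is $0$, we get $|\partial_zP(z_0)|=R/r$. Hence the Lagrange polynomial $P(z)/((z-z_0)\partial_zP(z_0))$ has absolute value at most $1$ at every periodic point.

Write $D=\sum_{s\leq s_0}n_sd^s$ in base $d$. Divide $\{0,\dots,D-1\}$ into $n_s$ intervals of length $d^s$ for each $s$, the longest first. An interval of length $d^s$ starts at a number $\sum_{i\geq s}m_id^i$ with $0\leq m_i<d$. Assign to it the $d^s$ Lagrange polynomials above, each multiplied by $\prod_i f^i(z)^{m_i}$. At periodic points these products are at most $R^{d(s_0-s+1)}$. They form a basis of the polynomials of degree less than $D$. Its matrix in the monomials is block triangular, and each diagonal block has the determinant of an inverse Vandermonde matrix on the roots of $f^s-y$. So the left side of \eqref{local} is at most $\sum_sn_sd^s\bigl(sL_v+C(s_0-s+1)\bigr)$, which proves the claim.
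\end{proof}

\section{Equidistribution}\label{equi}

Equidistribution of small points is well known~\cite{BR,FRL}, and Yap~\cite{Yap} has made it quantitative in higher dimension. We need a version that holds in almost every fiber and is insensitive to changes of the coordinate $z$. Our proof is a variant of the determinant method for Fekete points~\cite{BBW,DMN}.

Let $r\in\{1,2\}$, and let $[\cdot,\cdot]$ be the chordal distance on $\mathbb P^1$, of diameter $1$.

\begin{defn}
A real function $\varphi$ on $E\subset\C^r$ has \emph{cost} at most $\mathsf c$ if
\[
|\varphi(z)-\varphi(z^*)|^2\leq\sum_i\alpha_i[R_i(z),R_i(z^*)]^2\qquad(z,z^*\in E),
\]
where each $R_i$ is a rational function of one of the coordinates, $\alpha_i\geq0$, and $\sum\alpha_i\deg R_i\leq\mathsf c$.
\end{defn}

Composing with $f^k$ multiplies the cost by at most $d^k$. For functions with values in $[0,1]$, the cost of a product of two is at most twice the sum of the costs.

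Let $P_N$ be the space of polynomials of degree less than $N$ in each of $r$ variables, and let $V=N^r$. For a $V$-tuple $\mathbf p$ of points, let $\det\mathbf p$ be the determinant of the monomials of $P_N$ at these points, and let $\varphi(\mathbf p)$ be the sum of the values of $\varphi$.

\begin{lem}\label{two}
Suppose that $|\det|\leq\Delta$ on $E^V$, and that $\varphi$ has cost at most $\mathsf c$ on $E$. Then for all $\mathbf p,\mathbf p^*\in E^V$ with nonzero determinants and all $s>0$,
\[
s\,|\varphi(\mathbf p)-\varphi(\mathbf p^*)|\leq2\log\frac{4^V\Delta^2}{|\det\mathbf p\,\det\mathbf p^*|}+\frac{s^2\mathsf cV}{N}.
\]
\end{lem}
\begin{proof}
We may assume that $E$ is the union of $\mathbf p$ and $\mathbf p^*$. For real $s$, put $\Theta(s)=\log\sum_I|\det I|^2e^{s\varphi(I)}$, where $I$ runs over the $V$-element subsets of $E$. Let $\Pi$ be the orthogonal projection of $\ell^2(E)$ onto $e^{s\varphi/2}P_N$. The variance formula for determinantal processes (see~\cite[Lemma 6.2]{Berman}) gives
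\[
\Theta''(s)=\tfrac12\sum_{z,z^*}(\varphi(z)-\varphi(z^*))^2|\Pi(z,z^*)|^2.
\]
Let $R=U_1/U_2$ be a rational function of one coordinate, in lowest terms, of degree $n<N$. Put $Z=(U_1,U_2)/\|(U_1,U_2)\|$. Let $P^-\subset P_N$ consist of the polynomials of degree less than $N-n$ in that coordinate, so that $V^-=\dim P^-=V-nV/N$. Let $\Pi^-$ be the projection onto $\|(U_1,U_2)\|e^{s\varphi/2}P^-$. Multiplication by either component of $Z$ sends the range of $\Pi^-$ into that of $\Pi$. Hence
\[
V^-=\sum_{i=1}^2\operatorname{tr}(\Pi Z_i\Pi^-\overline{Z_i})=\sum_{z,z^*}\Pi(z,z^*)\langle Z(z^*),Z(z)\rangle\Pi^-(z^*,z).
\]
By Cauchy--Schwarz, $\sum|\Pi(z,z^*)|^2|\langle Z(z^*),Z(z)\rangle|^2\geq V^-$. Subtracting this from $\sum|\Pi|^2=V$ gives
\[
\sum_{z,z^*}[R(z),R(z^*)]^2|\Pi(z,z^*)|^2\leq nV/N,
\]
which is also true, trivially, for $n\geq N$. Thus $\Theta''\leq\mathsf cV/N$, and $\Theta(s)+\Theta(-s)\leq2\Theta(0)+s^2\mathsf cV/N$. Now bound $\Theta(0)$ by $\log(4^V\Delta^2)$, and keep one term in each sum on the left.
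\end{proof}

\begin{prop}\label{equid}
Let $\mathbf x$ be $x_j$ or a pair $(x_j,x_{j'})$, and let $r$ be $1$ or $2$ accordingly. Let $N$ be a large power of $d$. Suppose that no nonzero element of $P_N$ with coefficients in $F$ vanishes at $\mathbf x$, and let $1\leq H\leq N^{1/4}$. Then for all $b\in B_H$ outside a set of area at most $C\exp(-N^{1/4})$, every $\varphi$ of cost at most $\mathsf c$ on $\cK_b^r$ satisfies
\[
\Bigl|\frac1M\sum_{y\in Y_b}\varphi(\mathbf x(y))-\int\varphi\,d\mu_b^{\otimes r}\Bigr|\leq\mathsf c^{1/2}N^{-1/3}.
\]
\end{prop}
\begin{proof}
The polynomials in $P_N$ vanishing at all conjugates of $\mathbf x$ form a space defined over $F$, which is therefore zero. So some $V$-tuple $\mathbf p$ of conjugates has $\det\mathbf p\neq0$. As in~\cite{Benedetto}, we may compute $\det$ using the monic polynomials $\prod_if^i(z)^{m_i}$, $0\leq m_i<d$, in place of the powers of $z$. This shows that $|\det|\leq(2+|t(b)|)^{CV\log N}$ on tuples in $\cK_b^r$. By \eqref{integral}, it also shows that $\det\mathbf p$ becomes integral over $\Z[t]$ after multiplication by a power of $Q$ with exponent at most $CV\log N$.

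Let $F_1$ be the Galois closure of $F(x)/F$. The norm of $\det\mathbf p$ from $F_1$ to $\Q(t)$ is a nonzero polynomial. Its degree and the logarithm of its denominator are at most $C[F_1:F]V\log N$. Apply P\'olya's inequality with radius $\exp(-N^{1/4})$, and use the upper bound at the other points of $B$ over $t(b)$. For $b$ outside a set of the stated area, we find that the average of $\log|\det\mathbf p|$ over the points of $F_1$ above $b$ is at least $-CVN^{1/4}\log N$. The corresponding average of $\varphi(\mathbf p)/V$ is the fiber average in the statement.

Let $\mathbf p^*$ be a product of $r$ independent samples of $N$ points from $\mu_b$. Then $\det\mathbf p^*$ is a product of Vandermonde determinants, so $\log|\det\mathbf p^*|$ has expectation $0$. The expectation of $\varphi(\mathbf p^*)/V$ is $\int\varphi\,d\mu_b^{\otimes r}$. Averaging Lemma~\ref{two} bounds the required difference by $Cs^{-1}N^{1/4}\log N+s\mathsf c/N$. Optimize in $s$.
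\end{proof}

For $r=1$ the hypothesis holds with some $N>M/d$. For $r=2$, put
\[
q=\lceil\tfrac1{20}\log_dM\rceil,\qquad N=d^q,
\]
and call a pair \emph{generic} if it satisfies the hypothesis for this $N$. Write $\nu=\nu(x)$.

\begin{lem}\label{window}
Let $M$ be large. After replacing $x$ by a point of its cycle, there is an integer $\ell$ with $\frac12\log_dM\leq\ell\leq2\log_dM$ such that one of the following holds.
\begin{enumerate}
\item[(I)] $\ell=\nu$, and $(x_j,x_{j+i})$ is generic for all $j$ and all $i$ with $q\leq i\leq\ell/2$.
\item[(II)] $\ell\geq\frac{21}{20}\log_dM$, and $(x_j,x_{j+i})$ is generic whenever $j\geq0$ and $q\leq i\leq\ell-j$.
\end{enumerate}
\end{lem}
\begin{proof}
If $i\geq q$ and $0\neq P\in P_N$, then $P(z,f^i(z))$ is nonzero of degree less than $Nd^i$. So $(x_j,x_{j+i})$ is generic unless $d^i>M/N$. Since $M\leq d^\nu$, this gives (I) when $\nu\leq\frac53\log_dM$.

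Otherwise put $\ell=\lceil\frac{21}{20}\log_dM\rceil$, and suppose that (II) fails at every point of the cycle. Then each interval $[j,j+\ell]$ contains a nongeneric pair whose gap $i$ satisfies $d^{\ell-i}\leq dN^2$. Pull back its equation in the first variable and push it forward in the second. This shows that $(x_j,x_{j+\ell})$ lies on an $F$-irreducible curve $Z_j$ of degree at most $N^4$. We index these curves by $j$ modulo the period $n$ of $x$.

The curves $Z_j$ and $(f\times f)^{-1}(Z_{j+1})$ share $M>dN^8$ points. By B\'ezout's theorem, $f\times f$ maps $Z_j$ into $Z_{j+1}$, so its $n$th iterate maps $Z_0$ into itself. The geometric components of $Z_0$ are conjugate, so they are all periodic. They are not horizontal or vertical lines, because $x$ and $x_\ell$ have degree $M>N^4$. By Theorem~\ref{MS}(2), $\nu$ divides $\ell-i$ or $\ell+i$ for some $0\leq i\leq4q$. But both numbers lie strictly between $0$ and $\nu$.
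\end{proof}

\section{Intersections with Critical Orbits}\label{intersections}

Let $M$ be large, and fix $\ell$ as in Lemma~\ref{window}. We write $\fo$ for any quantity that is $O(\ell^{-s})$ for every $s$, uniformly in $x$ and in all auxiliary choices. Put $\beta=1/(4d^p)$, and set
\[
A=\ell^{1/(1+\kappa)},\qquad\eta=e^{-A\log^3\ell},\qquad\tau=e^{-\epsilon\ell},\qquad\epsilon_0=e^{-\ell^4}.
\]
Here $\epsilon<\beta/(100d)$ is a fixed positive constant, small enough that $\tau^{-1}\leq M^{1/1000}$. Let $m$, $k$ and $J$ be the least integers with
\[
d^m\geq\ell^3,\qquad d^k\geq\eta^{-10},\qquad d^J\geq\tau^{-3}.
\]
Then $\eta=\fo$ and $e^{CA}=\eta^{-o(1)}$, while $\eta^{-1}$ and $d^k$ are $\tau^{-o(1)}$.

Take $l=\lceil\log^2\ell\rceil$ in Lemma~\ref{basic}. Over $B_{2A}$ we obtain:
\begin{gather}
G\text{ changes by $\fo$ when $(t,z)$ moves by at most }\eta^{1/2},\label{holder}\\
\int\theta\,dT_\xi\leq\eta^{-1/2}\int\theta\,(1+|\xi'|^2)\,d\lambda+\fo\int|dd^c\theta|.\label{slow}
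\end{gather}
Suppose that $\xi,\xi^*$ are meromorphic on $\overline B$ with poles in $S$, and that $\theta$ is the cutoff of $\{b\in B_{A+1}:|\xi-\xi^*|\leq R\}$ with $R\leq\eta$. Then \eqref{holder} and \eqref{cutoff} give
\begin{equation}\label{close}
\int\theta\,dT_\xi\leq\int\theta\,dT_{\xi^*}+\fo\cdot(1+\deg\xi+\deg\xi^*).
\end{equation}

Consider, for $a\in\cA$, $c\in\cC$ and $0\leq i\leq k$, the nonzero functions among
\begin{equation}\label{list}
a_k,\qquad a_k',\qquad a_i-c,\qquad a_k-c_i.
\end{equation}
Let $\Sigma\subset\C$ consist of the values of $t$ at their zeros in $B$ and the critical values of $t$. Then $|\Sigma|\leq Ckd^k$. Put
\[
\varrho=\Bigl(1+\sum_{t_0\in\Sigma}|t-t_0|^{-2}\Bigr)^{-1/2},\qquad\delta=\tau\varrho.
\]
The function $\varrho$ is $1$-Lipschitz, $\log\varrho$ is a gauge of mass at most $C|\Sigma|$, and
\begin{equation}\label{volume}
\int_{B_{2A}\cap\{\varrho\geq e^{-2\ell^3}\}}\varrho^{-2}\,d\lambda\leq e^{CA}+C|\Sigma|\ell^3=\tau^{-o(1)}.
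\end{equation}
A function $h$ in \eqref{list} has degree at most $Cd^k$. So a branch of $\log h$ cannot cover a disc of radius larger than $Cd^k$, and Bloch's theorem gives
\begin{equation}\label{bloch}
|h'/h|\leq Cd^k/\min(1,\dist(t,\Sigma))\leq Cd^k/\varrho.
\end{equation}
In particular, $h$ and $\delta$ are constant up to a factor $1+O(\tau^{1/2})$ on $D(b,100\delta(b))$.

Now fix $a\in\cA$ and an index $j$, and put
\[
\gamma=a_k,\qquad w=x_{j+k}.
\]
For $\xi$ holomorphic on $\overline B\setminus S$, define a measure on the part of $Y$ above this set by
\[
I_\xi=\tfrac1M\,dd^c\log\max(|w-\xi|,\epsilon_0).
\]
This is $1/M$ times the counting measure of the zeros of $w-\xi-\zeta$, averaged over $|\zeta|=\epsilon_0$. We identify functions and sets on $B$ with their pullbacks to $Y$.

\begin{lem}\label{compare}
Let $\theta$ be smooth with support in $B_{2A}$. If $\int|dd^c\theta|\leq M^{1/10}$ and $|dd^c\theta|\leq\exp(M^{1/5})\,d\lambda$, then $\int\theta\,dI_\xi=\int\theta\,dT_\xi+\fo$.
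\end{lem}
\begin{proof}
On $\cK_b$, the function $\varphi(z)=\log\max(|z-\xi(b)|,\epsilon_0)$ has oscillation $O(\ell^4)$. Cutting its range into unit intervals shows that it has cost $O(\ell^8)$. Its integral against $\mu_b$ is the mean of $G_b$ on the circle of radius $\epsilon_0$ about $\xi(b)$. Apply Proposition~\ref{equid}, and Lemma~\ref{basic}(2) with $l=\ell^2$. They show that the fiber average of $\varphi(w)$ is within $M^{-1/4}$ of $G(\xi)$, outside a set of area $C\exp(-(M/d)^{1/4})$. Everywhere on $B_{2A}$ it is within $C\ell^4$ of $G(\xi)$. Integrate by parts.
\end{proof}

Every cutoff used below satisfies these hypotheses. Indeed, it is built from $\varrho$ and from functions $h$ of degree at most $M^{1/15}$ with $\log|h'|\leq M^{1/10}$ on $B_{2A}$. Wherever such a factor varies on the support of the cutoff, the relevant $|h|$ and $\varrho$ are at least $e^{-\ell^4}$.

\begin{defn}
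Put $R_i=\epsilon^2\ell/(1+|i-\log_d\ell|)^2$. Let $\cG$ be the set of $b\in B_A$ at which the following hold for all $c\in\cC$:
\begin{enumerate}
\item[(a)] $\varrho\geq e^{-\ell^3}$, $|\gamma|\leq\eta^{-1}$ and $|\gamma'|\geq\eta^{-3}$;
\item[(b)] $|\gamma-c_i|\geq\eta$ for $1\leq i\leq k-m$, and $|a_i-c|\geq\eta$ for $m<i\leq k$;
\item[(c)] $|a_i-c|\geq e^{-R_i}$ for $0\leq i\leq m$, unless $a_i=c$ identically.
\end{enumerate}
\end{defn}

\begin{lem}\label{good}
We have $I_\gamma(\cG)\geq d^k(\hh(a)-C/\ell)$.
\end{lem}
\begin{proof}
Lemmas~\ref{decay} and~\ref{compare} give this bound for $I_\gamma(B_A)$. The inequality $|\gamma|\leq\eta^{-1}$ holds on the support of $I_\gamma$ over $B_A$. For each other inequality, let $\theta$ be the cutoff of the set where it fails. By Lemma~\ref{compare}, it suffices to show that the integrals $\int\theta\,dT_a$ have sum $O(1/\ell)$.

For the bound on $\varrho$, the support of $\theta$ has area at most $C|\Sigma|^2e^{-2\ell^3}$. Lemma~\ref{basic}(3) with $l=\lceil\ell^{3/2}\rceil$ shows that the integral is $\fo$. For the bound on $\gamma'$, apply \eqref{slow} to $\xi=\gamma$. The integral is at most $d^{-k}(\eta^{-7}+\fo\, d^k)=\fo$.

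For (b), inequality \eqref{close} bounds the integrals by $Cd^{i-k}+\fo$ and $Cd^{-i}+\fo$ respectively. Their sum is $O(\ell^{-3})$.

For (c), note that $e^{-R_i}\leq\eta$. By \eqref{close} and Lemma~\ref{loj}, the sum of the integrals is at most
\[
C\sum_{i\leq m}d^{-i}\min\bigl(1,(d^i/R_i)^{1+\kappa/2}\bigr)+\fo.
\]
The terms with $d^i\geq\ell$ contribute $O(1/\ell)$. A term with $s=\log_d\ell-i>0$ is at most $C\ell^{-1}d^{-\kappa s/2}(1+s)^3$, so these also contribute $O(1/\ell)$.
\end{proof}

Let $\cG'$ and $\cG''$ be the unions of the discs $D(b,10\delta(b))$ and $D(b,100\delta(b))$ over $b\in\cG$. They lie in $B_{A+1}$. By \eqref{bloch}, the inequalities (a)--(c) hold on $\cG''$ up to a factor $2$, and there
\begin{equation}\label{sizes}
e^{-2\ell^3}\leq\delta\leq\tau,\qquad\tfrac12\eta^{-3}\leq|\gamma'|\leq e^{2\ell^3},\qquad\delta|\gamma'|\leq\tau^{4/5}.
\end{equation}
On $\cG''\times\C$, define $\Lambda=\partial_zf^J$, $W=\partial_tf^J$, and
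\[
\sigma=\frac{z-\gamma}{\delta\gamma'},\qquad
\cN=\frac{\ell^3\max\bigl(|W|,(\eta\delta)^{-1}\bigr)}{|\Lambda\gamma'|}.
\]
We also view these as functions on $Y$ by setting $z=w$. From $w_J'=\Lambda w'+W$ we get
\begin{equation}\label{speed}
|w'|\leq\ell^{-3}\cN\,|\gamma'|\,(1+\eta\delta|w_J'|).
\end{equation}
The point is that $\cN$ controls the speed of $w$ but depends only on its position, so equidistribution applies to it.

Define a measure on $Y$ by
\[
d\fm=\frac{d\lambda}{\pi M\delta^2}.
\]
By \eqref{volume}, $\fm(\cG'')\leq\tau^{-3}$. The function $w_J$ has degree at most $CM$ and is bounded by $e^{CA}$ over $\cG''$. Hence
\begin{equation}\label{area}
\int_{\cG''}(\eta\delta|w_J'|)^2\,d\fm\leq\eta^2e^{CA}=\fo.
\end{equation}

Let $y\in Y$ lie over $b\in\cG''$. Call $y$ \emph{defective} if $\cN\geq1$, or if $|w_i-c|\leq\eta/2$ for some $c\in\cC$ and $0\leq i\leq q$. Call $y$ \emph{free} if $D(b,\eta)$ lifts isomorphically to a disc about $y$. In that case Cauchy's estimate gives $|w'|,|w_J'|\leq\eta^{-2}$ on the lift of $D(b,\eta/2)$. The count of unramified discs in the next proof is a standard device from the theory of laminar currents~\cite{BLS}.

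\begin{lem}\label{rare}
Let $s\in\C$ with $|s|\leq7\tau$, and let $\xi=\gamma+s\gamma'$. Among the points over $\cG''$ where $|s|\leq7\delta$, those that are defective or not free have $I_\xi$-measure at most $\fo\, d^k$.
\end{lem}
\begin{proof}
Cover $B_{A+1}$ by discs $D(b,\eta/4)$ such that the discs $D(b,2\eta)$ have bounded overlap. A point that is not free lies in a component $U$ of degree at least $2$ over one of the larger discs. By Riemann--Hurwitz and Proposition~\ref{fekete}, these components have total degree at most $C\ell M$.

Let $u$ be the average of $\log\max(|w-\xi|,\epsilon_0)$ over the sheets of $U$. Where $\dist(t,\Sigma)\geq\tau^{1/2}$, we have $|\xi/\gamma-1|\leq\frac12$ by \eqref{bloch}, and so $|u-d^kG(a)|\leq C\ell^4$. Since $|\Sigma|\tau^{1/2}=o(\eta)$, this holds on two circles about $b$ with radii in $(\eta/4,\eta/2)$ and $(\eta,2\eta)$. By \eqref{holder} and Jensen's formula, $dd^cu$ has mass at most $\fo\, d^k$ on $D(b,\eta/4)$. Summing over $U$ disposes of the points that are not free.

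On the support of $I_\xi$ we have $|w-\xi|=\epsilon_0$. So replacing $w$ by $\xi$ changes $\Lambda$, $W$ and the first $q$ iterates by at most $e^{CA\ell}\epsilon_0$. Suppose that such a point is free and has $\cN\geq1$. Then $|W|\leq\eta^{-2}(1+|\Lambda|)$. Together with \eqref{sizes}, this gives $|\Lambda\gamma'|+|W|\leq C\ell^3/(\eta\delta)$. Also $|\xi'|\leq2|\gamma'|$ by \eqref{bloch}. The chain rule now shows that the point lies over
\[
\{b\in B_{A+1}:\ \varrho\geq\tfrac12e^{-\ell^3},\ \ \varrho\,|\xi_J'|\leq\eta^{-2}\tau^{-1}\}.
\]
For the cutoff $\theta$ of this set, \eqref{slow} and \eqref{volume} give
\[
\int\theta\,dT_\xi=d^{-J}\int\theta\,dT_{\xi_J}\leq d^{-J}\bigl(\tau^{-2-o(1)}+\fo\, d^{J+k}\bigr)\leq\fo\, d^k.
\]
If instead $|w_i-c|\leq\eta/2$, then $|\xi_i-c|\leq\eta$. For the cutoff of this set, \eqref{close} gives $\int\theta\,dT_\xi\leq d^{-i}(C+\fo\, d^{i+k})\leq\fo\, d^k$. In both cases Lemma~\ref{compare} completes the proof.
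\end{proof}

\begin{prop}\label{tube}
The following hold.
\begin{enumerate}
\item The points over $\cG'$ with $|\sigma-1|\leq1-2/\ell$ and $\cN\leq1$ have $\fm$-measure at least $d^k(\hh(a)-C/\ell)$.
\item The defective points over $\cG''$ with $|\sigma|\leq5$ and $\cN\leq10$ have $\fm$-measure at most $\fo\, d^k$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E$ be the set of defective points over $\cG''$ at which
\begin{equation}\label{calm}
|\sigma|\leq6,\qquad|w'|\leq|\gamma'|/\ell,\qquad\eta\delta|w_J'|\leq1.
\end{equation}
For $|\zeta|=\epsilon_0$, the meromorphic function $s=(w-\gamma-\zeta)/\gamma'$ satisfies $|s|\leq7\delta$ and $|s'|\geq\frac12$ on $E$. Use it as the variable of integration, and average over $\zeta$. By Lemma~\ref{rare},
\[
\fm(E)\leq C\int_{|s|\leq7\tau}\frac{I_{\gamma+s\gamma'}(E\cap\{|s|\leq7\delta\})}{\max(|s|,e^{-2\ell^3})^2}\,d\lambda(s)\leq\fo\, d^k.
\]
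Now (2) follows from \eqref{speed} and \eqref{area}.

By Lemmas~\ref{good} and~\ref{rare}, for some $\zeta$ the function $w-\gamma-\zeta$ has at least $Md^k(\hh(a)-C/\ell)$ free zeros over $\cG$. On the disc of radius $10\delta$ about such a zero, with coordinate $t_1$, we have
\[
w-\gamma-\zeta=-\gamma'\cdot(t-t_1)(1+O(\eta)).
\]
So these zeros are simple, and the discs of radius $3\delta$ about them are disjoint. In each disc, the set where $|\sigma-1|\leq1-2/\ell$ has $\fm$-measure at least $(1-C/\ell)/M$ and satisfies \eqref{calm}. Removing $E$ gives (1).
\end{proof}

\section{Ramification and Monodromy}\label{monodromy}

Proposition~\ref{tube} counts the places where $x_{j+k}$ crosses $a_k$. We now select those at which $x_j$ itself is close to $a$, and show that they carry monodromy.

\begin{lem}\label{branch}
Let $b\in\cG''$, and let $\Omega_b$ be the component of $f_b^{-k}(D(\gamma,\tau^{1/2}))$ containing $a$. Then $f^i(\Omega_b)\subset D(a_i,\tau^\beta)$ for $0\leq i\leq k$, and $a$ is the only preimage of $\gamma$ in $\Omega_b$. The map $f^k$ has degree $e_a$ on $\Omega_b$.
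\end{lem}
\begin{proof}
For $i\geq m$, condition (b) gives an inverse branch of $f^{k-i}$ on $D(\gamma,\eta/2)$ sending $\gamma$ to $a_i$. It is bounded by $C\eta^{-1}$. By Cauchy's estimate, $f^i(\Omega_b)\subset D(a_i,\tau^{1/3})$.

For $i<m$, let $n_i$ be the local degree of $f$ at $a_i$ over $F$, so that $\prod n_i=e_a$. Put $\rho_i=\frac12e^{-R_i}$. By (c), every critical point not identically equal to $a_i$ is at distance at least $\rho_i$ from it. Integrating $\partial_zf$ gives
\[
|f(a_i+u)-a_{i+1}|\geq\tfrac12\rho_i^d|u|^{n_i}\qquad\text{for }|u|\leq\rho_i/(100d).
\]
Put $r_m=\tau^{1/3}$ and $r_i=(2\rho_i^{-d}r_{i+1})^{1/n_i}$. Since $\sum R_i\leq4\epsilon^2\ell$, we have
\[
r_i\leq\tau^{1/(3e_a)}e^{4d\epsilon^2\ell}\ell^C\leq\tau^\beta\leq\rho_i/(100d).
\]
By descending induction, $f^i(\Omega_b)\subset D(a_i,r_i)$. The only preimage of $a_{i+1}$ in this disc is $a_i$, with multiplicity $n_i$.
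\end{proof}

Thus $f^k=\gamma+\tau^{1/2}\phi^{e_a}$ on $\Omega_b$, where $\phi$ maps $\Omega_b$ conformally to the unit disc. The union $\Omega$ of the sets $\{b\}\times\Omega_b$ is open. It is also closed in $\{|f^k-\gamma|<\tau^{1/2}\}$, because the degree $e_a$ does not depend on $b$.

For $b\in B$, consider the loop $b_\vartheta$ given by $t(b_\vartheta)=t(b)+\delta(b)(1-e^{\mathrm i\vartheta})$. For almost every $b$ it avoids the branch points of $Y$. For $y\in Y_b$, let $y_\vartheta$ be its lift starting at $y$, and let $\omega(y)$ be the number of turns after which the lift first closes. Since $\delta$ is $\tau$-Lipschitz, each map $y\mapsto y_\vartheta$ is injective and preserves $\fm$ up to a factor $1+O(\tau)$.

Let $0\leq j<\ell$. Call $i\geq0$ \emph{admissible} for $j$ if $i\leq\ell/2$ in case (I) of Lemma~\ref{window}, and if $i\leq\ell-j$ in case (II).

\begin{prop}\label{passage}
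Let $\cP_{j,a}$ be the set of $y\in Y$ such that
\begin{enumerate}
\item[(a)] $\omega(y)\geq e_a$;
\item[(b)] $|x_j-a|\leq\tau^\beta$;
\item[(c)] $|x_{j+i}-c|>\tau^\beta$ for all admissible $i$ and all $c\in\cC$ not identically equal to $a_i$.
\end{enumerate}
Then $\fm(\cP_{j,a})\geq e_a\hh(a)-C/\ell$.
\end{prop}
\begin{proof}
\emph{Step 1: passing to the branch $\Omega$.} Let $\psi:\cG''\times\C\to[0,1]$ be measurable, vanish for $|\sigma|\geq6$, and have cost at most $M^{1/15}$ in each fiber. Put $\tilde\psi=1_\Omega\cdot\psi\circ f^k$. By \eqref{sizes} and Koebe's theorem, the support of $\tilde\psi(b,\cdot)$ lies in a disc about $a$ whose double is contained in $\Omega_b$. So $1_\Omega$ may be replaced by a bump function of bounded cost, and $\tilde\psi$ has cost at most $Cd^kM^{1/15}$. Since $f^*\mu_b=d\cdot\mu_b$, we have $\int\tilde\psi\,d\mu_b=e_ad^{-k}\int\psi\,d\mu_b$. Apply Proposition~\ref{equid} to both $x_j$ and $w$. Over $\cG''$ the measure $\fm$ has mass at most $\tau^{-3}$ and density at most $e^{4\ell^3}$, so
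\begin{equation}\label{transfer}
\int\tilde\psi(x_j)\,d\fm=e_ad^{-k}\int\psi(w)\,d\fm+\fo.
\end{equation}

In each fiber, $\cN$ is the larger of the moduli of two rational functions of degree at most $d^J$. Hence we can choose $\psi$ of cost $O(\ell^2+d^J)$, supported over $\cG'$, that equals $1$ on the set in Proposition~\ref{tube}(1) and vanishes unless $|\sigma-1|<1-1/\ell$ and $\cN<2$. Fix this $\psi$, and put $\Psi=\tilde\psi(x_j)$. By \eqref{transfer},
\begin{equation}\label{mass}
\int\Psi\,d\fm\geq e_a\hh(a)-C/\ell.
\end{equation}
Next let $\cZ$ be the set of points over $\cG''$ with $x_j\in\Omega_b$, $|\sigma|\leq4$ and $\cN\leq8$, at which either $\cN\geq2$ or $|w_i-c|\leq\eta/4$ for some $c\in\cC$ and $i\leq q$. These conditions on $w$ have a majorant of cost $O(\ell d^q+d^J)$ supported on the set in Proposition~\ref{tube}(2). So \eqref{transfer} gives $\fm(\cZ)=\fo$.

\emph{Step 2: conditions (b) and (c).} Let $\Psi(y)>0$. Lemma~\ref{branch} and the definition of $\cG$ give (b), and also (c) for $i\leq k$. If $y\notin\cZ$, then (c) holds for $i\leq k+q$. For larger admissible $i$, the pair $(x_j,x_{j+i})$ is generic. Apply Proposition~\ref{equid} to the product of $\tilde\psi(z_1)$ and a bump function of $z_2$ that equals $1$ on $D(c,\eta)$ and is supported in $D(c,2\eta)$. This product has cost at most $\tau^{-4}$, and $\mu_b(D(c,2\eta))=\fo$ by \eqref{holder}. Hence
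\[
\int_{|x_{j+i}-c|\leq\eta}\Psi\,d\fm\leq\fo\int\Psi\,d\fm+\tau^{-5}M^{-1/60}+\fo.
\]
Summing over $i$ and $c$, we see that \eqref{mass} remains true after imposing (c).

\emph{Step 3: condition (a).} It remains to show that (a) holds on $\{\Psi>0\}$ outside a set of $\fm$-measure $\fo$. Follow $y_\vartheta$ for $0\leq\vartheta\leq2\pi e_a$. By \eqref{area}, we may discard those $y$ for which $\int\eta\delta|w_J'|(y_\vartheta)\,d\vartheta\geq1$. As long as $|\sigma|\leq4$ and $\cN\leq8$, the point $x_j$ stays in $\Omega$. By \eqref{speed}, $w$ moves by at most $C\ell^{-3}\delta|\gamma'|$ during this time. Therefore
\begin{equation}\label{circle}
\sigma(y_\vartheta)=\sigma(y)-1+e^{\mathrm i\vartheta}+O(\ell^{-3}),
\end{equation}
and in particular $|\sigma|$ stays below $3$.

Suppose that $\cN$ reaches $8$. Then on some arc in $\cZ$, one of the two terms defining $\cN$ goes from $2$ to $8$ and stays between these values. Along this arc $\log|h|$ changes by at least $1$, where $h$ is $W/\Lambda$ or $\Lambda$. By \eqref{sizes}, $\bigl|\log|h|\bigr|\leq\ell^4$ there. By the chain rule, $\Lambda$ and $W$ are sums of products of at most $J$ partial derivatives of $f$ evaluated at periodic points. So $h$ is a meromorphic function of degree at most $CJM$ on the completion of $Y$, and
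\[
\int_{|\log|h||\leq\ell^4}\delta^2|h'/h|^2\,d\fm\leq CJ\ell^4.
\]
By Fubini and Cauchy--Schwarz, the points $y$ in question have measure at most $C(\fm(\cZ)J\ell^4)^{1/2}=\fo$. We discard them too.

For the remaining $y$, equation \eqref{circle} holds throughout. Suppose that $\omega(y)<e_a$. Since $|\sigma(y)-1|<1-1/\ell$, the function $w-\gamma=\delta\gamma'\sigma$ has winding number $\omega(y)$ along the closed lift. On the other hand, $f^k(z)-\gamma=(z-a)^{e_a}U(b,z)$, where $U$ does not vanish on $\Omega$. The fibers of $\Omega$ are simply connected and $a$ is a section of $\Omega$. So $U$ has a continuous logarithm on the part of $\Omega$ over the disc bounded by the loop. Hence the winding number is divisible by $e_a$, a contradiction.
\end{proof}

\begin{prop}\label{lower}
We have $\Ram(Y)\geq M(\chi\ell-C)$.
\end{prop}
\begin{proof}
The monodromy of the loop at $b$ is a product of the local monodromies inside it. So the ramification over the enclosed disc is at least $\sum_{y\in Y_b}(1-1/\omega(y))$. The points $b$ whose loop encloses a given point have measure at most $1+O(\tau)$ for $d\lambda/(\pi\delta^2)$. Therefore
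\begin{equation}\label{index}
\int_Y(1-1/\omega)\,d\fm\leq(1+O(\tau))\Ram(Y)/M.
\end{equation}

Choose a constant $i_0$ such that $a_i\notin\cC$ for all $a\in\cA$ and $i>i_0$. We claim that the sets $\cP_{j,a}$ with $0\leq j<\ell-i_0$ and $a\in\cA$ are disjoint. Suppose that $y\in\cP_{j,a}\cap\cP_{j^*,a^*}$, where $j\leq j^*$ and $(j,a)\neq(j^*,a^*)$. By Lemma~\ref{types}(1), $a_{j^*-j}\neq a^*$. So (b) and (c) show that $j^*-j$ is not admissible for $j$. We are then in case (I), and $i=\nu-(j^*-j)$ satisfies $i_0<i<\ell/2$. Now $x_{j^*+i}=\zeta x_j$ for some rotation $\zeta\in\Gamma$. At $y$ this is within $\tau^\beta$ of $\zeta a\in\cC$, which contradicts (c) for $(j^*,a^*)$.

By Proposition~\ref{passage} and Lemma~\ref{types}(2), the left side of \eqref{index} is therefore at least
\[
(\ell-i_0)\sum_{a\in\cA}(1-1/e_a)\bigl(e_a\hh(a)-C/\ell\bigr)\geq\chi\ell-C.\qedhere
\]
\end{proof}

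\section{Proof of the Main Theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{degree}]
By Proposition~\ref{reduce}, we may work in the setting above. Only finitely many periodic points have bounded $M$, so we may assume that $M$ is large. Propositions~\ref{fekete} and~\ref{lower}, together with \eqref{positive}, give
\[
\ell\leq\log_dD+C.
\]
Since $D\leq M$, this excludes case (II) of Lemma~\ref{window}. Hence $\ell=\nu(x)$, and $D\geq d^{\nu(x)-C}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{obstruction} shows that (2) implies (1). Assume (1). Extending $K$ can only increase the number of factors, so we may assume that $g$ and $\Gamma$ are defined over $K$. For all large $n$, the roots of $\Phi_n$ are simple and have exact period $n$.

Write $f=L\circ g^r$ with $L\in\Gamma$. Let $x$ have exact period $n$, and put $\nu=\nu(x)$. Since $g$ maps $\Gamma$-orbits to $\Gamma$-orbits, we have $g^{rn}(x)\in\Gamma x$, and so $\nu$ divides $rn$. Also $f^\nu$ preserves $\Gamma x$, so $n\leq|\Gamma|\nu$. Thus $rn/\nu$ is a positive integer not exceeding $r|\Gamma|$, and $\nu$ takes at most $r|\Gamma|$ values on the roots of $\Phi_n$.

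For each value there are at most $|\Gamma|(\deg g)^\nu$ such roots. By Theorem~\ref{degree}, each of their Galois orbits has at least $C^{-1}(\deg g)^\nu$ elements. So $\Phi_n$ has at most $Cr|\Gamma|^2$ irreducible factors.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Baker} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006).

\bibitem{BR} M. Baker and R. Rumely, \emph{Equidistribution of small points, rational dynamics, and potential theory}, Ann. Inst. Fourier \textbf{56} (2006).

\bibitem{BLS} E. Bedford, M. Lyubich and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV}, Invent. Math. \textbf{112} (1993).

\bibitem{Benedetto} R. Benedetto, \emph{Preperiodic points of polynomials over global fields}, J. Reine Angew. Math. \textbf{608} (2007).

\bibitem{Trends} R. Benedetto et al., \emph{Current trends and open problems in arithmetic dynamics}, Bull. Amer. Math. Soc. \textbf{56} (2019).

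\bibitem{Berman} R. Berman, \emph{Determinantal point processes and fermions on complex manifolds: bulk universality}, arXiv:0811.3341.

\bibitem{BBW} R. Berman, S. Boucksom and D. Witt Nystr\"om, \emph{Fekete points and convergence towards equilibrium measures on complex manifolds}, Acta Math. \textbf{207} (2011).

\bibitem{Bousch} T. Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, thesis, Universit\'e Paris-Sud, 1992.

\bibitem{BH} B. Branner and J. H. Hubbard, \emph{The iteration of cubic polynomials. I}, Acta Math. \textbf{160} (1988).

\bibitem{BT} A. Bridy and T. J. Tucker, \emph{Finite index theorems for iterated Galois groups of cubic polynomials}, Math. Ann. \textbf{373} (2019).

\bibitem{CoxParry} D. Cox and W. Parry, \emph{Representations associated with elliptic surfaces}, Pacific J. Math. \textbf{114} (1984).

\bibitem{DMN} T.-C. Dinh, X. Ma and V.-A. Nguy\^en, \emph{Equidistribution speed for Fekete points associated with an ample line bundle}, arXiv:1505.08050.

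\bibitem{DP} J. Doyle and B. Poonen, \emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points}, Compos. Math. \textbf{156} (2020).

\bibitem{FG} C. Favre and T. Gauthier, \emph{Continuity of the Green function in meromorphic families of polynomials}, Algebra Number Theory \textbf{12} (2018); arXiv:1706.04676.

\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006).

\bibitem{GaoOu} Y. Gao and Y. Ou, \emph{The dynatomic periodic curves for polynomial $z\mapsto z^d+c$ are smooth and irreducible}, Sci. China Math. \textbf{57} (2014).

\bibitem{GY} D. Ghioca and H. Ye, \emph{A dynamical variant of the Andr\'e--Oort conjecture}, Int. Math. Res. Not. (2018).

\bibitem{Igusa} J. Igusa, \emph{Fibre systems of Jacobian varieties. III}, Amer. J. Math. \textbf{81} (1959).

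\bibitem{JiXie} Z. Ji and J. Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem{LS} E. Lau and D. Schleicher, \emph{Internal addresses in the Mandelbrot set and irreducibility of polynomials}, Stony Brook IMS preprint, 1994.

\bibitem{Manes} M. Manes, \emph{Moduli spaces for families of rational maps on $\mathbb P^1$}, J. Number Theory \textbf{129} (2009).

\bibitem{MS} A. Medvedev and T. Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. \textbf{179} (2014).

\bibitem{Morton} P. Morton, \emph{On certain algebraic curves related to polynomial maps}, Compositio Math. \textbf{103} (1996).

\bibitem{Nguyen} K. Nguyen, \emph{Some arithmetic dynamics of diagonally split polynomial maps}, Int. Math. Res. Not. (2015); arXiv:1304.3052.

\bibitem{Silverman} J. H. Silverman, \emph{The arithmetic of dynamical systems}, Graduate Texts in Mathematics 241, Springer, 2007.

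\bibitem{Yap} J. W. Yap, \emph{Quantitative equidistribution of small points for canonical heights}, arXiv:2410.21679.

\bibitem{YD} J. W. Yap and T.-C. Dinh, \emph{Lower bounds for Galois orbits of periodic points for polarized endomorphisms}, arXiv:2512.02343.

\end{thebibliography}

\end{document}
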